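\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\HS}{{\rm HS}}

\begin{document}
\small

\title{\bf Mean width and volumes of projections:\\ the Milman--Pisier inequality without the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize Let $K$ be a compact convex set in $\R^n$ with mean width $w(K)$, and let $v_k(K)$ be the largest volume radius of a $k$-dimensional projection of $K$. We prove that
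$$\sqrt{n}\,w(K)\ls C\sum_{k=1}^n\frac{v_k(K)}{\sqrt{k}}.$$
This removes the logarithmic factor from a 1987 inequality of V.~Milman and Pisier, and gives a sharp form of Dudley's volume criterion for the continuity of Gaussian processes. Using the recent solution of the Kannan--Lov\'asz--Simonovits problem, we show that the same sum bounds the expected supremum over $K$ of every isotropic log-concave process. As an application we estimate the width of a log-concave random polytope in an independent log-concave direction. The main ingredient is a bound for the variance of a Lipschitz map with values in $K$.
\end{abstract}

\section{Introduction}

This article asks to what extent the volumes of the projections of a convex set control its mean width. Let $K$ be a compact convex set in $\R^n$, with support function $h_K(y)=\max_{x\in K}\langle x,y\rangle$, and let $G$ be a standard Gaussian vector. The Gaussian width of $K$ is
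$$\ell^*(K)=\E\,h_K(G)\simeq\sqrt{n}\,w(K),$$
where $w(K)$ is the average of $h_K$ on the unit sphere. The volume numbers of $K$ are
\begin{equation}\label{eq:vk}
v_k(K)=\max_{F\in G_{n,k}}\left(\frac{|P_F(K)|}{\omega_k}\right)^{1/k},\qquad 1\ls k\ls n,
\end{equation}
where $P_F$ is the orthogonal projection onto $F$ and $\omega_k$ is the volume of the Euclidean unit ball of $\R^k$. The same definition, with a supremum, makes sense in a Hilbert space.

Urysohn's inequality, applied to $P_F(K)$, gives $\ell^*(K)\gr c\sqrt{k}\,v_k(K)$ for every $k$. Dudley \cite{Dudley} conjectured a partial converse in 1967: if $K$ is a compact symmetric convex subset of a Hilbert space and $v_k(K)=O(k^{-\alpha})$ for some $\alpha>1/2$, then the canonical Gaussian process has a continuous version on $K$. Twenty years later this was confirmed by means of the following estimate (see also \cite[Chapter 9]{Pisier}).

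\begin{theorem}[V.~Milman and Pisier, \cite{MP}]\label{th:MP}
For every symmetric convex body $K$ in $\R^n$,
\begin{equation}\label{eq:MP}
\ell^*(K)\ls C\sum_{k=1}^n\log(1+k)\,\frac{v_k(K)}{\sqrt{k}}.
\end{equation}
\end{theorem}

This inequality plays a role in the work of Giannopoulos, Hioni and Tsolomitis \cite{GHT} on the absolute convex hull $K_N$ of $N$ independent points drawn from an isotropic log-concave measure $\mu$. Following \cite{DGT}, they compare $K_N$ with the centroid body $Z_{\log N}(\mu)$. The projections of this body are again centroid bodies, so their volumes can be estimated, and E.~Milman \cite{EM} had converted this information into a bound on the mean width through Theorem~\ref{th:MP}. These works thus recover widths from volumes of projections. We show that this passage costs only an absolute constant, even when the direction is log-concave rather than Gaussian.

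The logarithm in \eqref{eq:MP} is Pisier's bound for the $K$-convexity constant of a $k$-dimensional normed space. To the best of our knowledge, the question whether it is needed has remained open since \cite{MP}. The optimal reverse Urysohn inequality, recently proved by Paouris and Pathak \cite{PP} and by Bizeul \cite{Bizeul}, allows one to replace it by $\sqrt{\log(1+k)}$. The cross-polytope shows that this line of argument can give nothing better (see Remark~\ref{rem:termwise}). Our first result removes the factor altogether.

\begin{theorem}\label{th:gauss}
For every compact convex set $K$ in $\R^n$,
\begin{equation}\label{eq:main}
\ell^*(K)\ls C\sum_{k=1}^n\frac{v_k(K)}{\sqrt{k}}\simeq\sum_{k=1}^n\ \max_{F\in G_{n,k}}|P_F(K)|^{1/k},
\end{equation}
where $C>0$ is an absolute constant.
\end{theorem}

The two sides of \eqref{eq:main} are equivalent for every rectangular box (Proposition~\ref{prop:box}). In infinite dimensions we obtain the next criterion.

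\begin{theorem}\label{th:GC}
Let $K$ be a compact convex subset of a Hilbert space. If $\sum_k v_k(K)/\sqrt{k}<\infty$, then the isonormal Gaussian process has a version with continuous sample paths on $K$.
\end{theorem}

Consider, for example, the condition $v_k(K)=O(k^{-1/2}(\log k)^{-\gamma})$. Theorem~\ref{th:MP} gives continuity for $\gamma>2$, and its refinement through \cite{PP} for $\gamma>3/2$. Theorem~\ref{th:GC} gives it for $\gamma>1$, and for $\gamma=1$ the process may be unbounded (Remark~\ref{rem:critical}).

Our method gives more than \eqref{eq:main}. For a symmetric compact convex set $K$, let $r_k(K)$ be the largest radius of a centered Euclidean ball contained in a $k$-dimensional projection of $K$. Clearly $r_k(K)\ls v_k(K)$. We write $\vartheta(X)^2$ for the Poincar\'e constant of a random vector $X$.

\begin{theorem}\label{th:logconcave}
Let $X$ be a centered log-concave random vector and $K$ a compact convex set in $\R^n$. Then
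\begin{equation}\label{eq:lc}
\E\,h_K(X)\ls C\vartheta(X)\sum_{k=1}^n\frac{r_k(K-K)}{\sqrt{k}}\ls 4C\vartheta(X)\sum_{k=1}^n\frac{v_k(K)}{\sqrt{k}}.
\end{equation}
In particular, if $X$ is isotropic then $\E\,h_K(X)\ls C'\sum_{k}v_k(K)/\sqrt{k}$. Here $C,C'>0$ are absolute constants.
\end{theorem}

The last assertion uses the bound $\vartheta(X)\ls C$ for isotropic log-concave vectors. This is the Kannan--Lov\'asz--Simonovits conjecture, proofs of which appear in the recent preprints \cite{BKL} and \cite{BK}. Theorems~\ref{th:gauss} and~\ref{th:GC} and inequality \eqref{eq:lc} do not depend on it.

The available route from Gaussian to isotropic log-concave vectors is the comparison $\E\,h_K(X)\ls C\sqrt{\log(1+n)}\,\ell^*(K)$ of Eldan and Lehec \cite{EL}, in the sharp form given in \cite{Bizeul}. Theorem~\ref{th:logconcave} avoids this second loss too. One consequence is that Dudley's entropy bound, with its subgaussian exponent $1/2$, holds for every isotropic log-concave process on a convex index set.

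\begin{theorem}\label{th:dudley}
Let $X$ be an isotropic log-concave random vector and $K$ a compact convex set in $\R^n$. Then
$$\E\max_{x\in K}\langle x,X\rangle\ls C\int_0^\infty\sqrt{\log N(K,\varepsilon B_2^n)}\,d\varepsilon,$$
where $N(K,\varepsilon B_2^n)$ is the least number of Euclidean balls of radius $\varepsilon$ that cover $K$.
\end{theorem}

In Section 6 we return to the setting of \cite{GHT}. There the width of $K_N$ is measured in a uniformly random direction; we allow an arbitrary isotropic log-concave one.

\begin{theorem}\label{th:polytope}
Let $x_1,\ldots,x_N$ be independent points with an isotropic log-concave law $\mu$ on $\R^n$, where $3\ls N\ls e^n$, and set $K_N={\rm conv}\{\pm x_1,\ldots,\pm x_N\}$. If $Y$ is an isotropic log-concave random vector independent of these points and $q=\log N$, then
\begin{equation}\label{eq:polytope}
c\sqrt{qn}\ls\E\,h_{K_N}(Y)\simeq\E\,h_{Z_q(\mu)}(Y)\ls C\bigl(\sqrt{qn}+q\log(1+q)\bigr).
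\end{equation}
For all $n$ and $N$ the upper bound is attained, up to an absolute constant, when $x_1$ and $Y$ have independent symmetric exponential coordinates.
\end{theorem}

All these results rest on one estimate, which is proved in Section 3. For a random vector $Y$ we write $\Var(Y)=\E\|Y-\E Y\|_2^2$.

\begin{theorem}\label{th:variance}
Let $K$ be a symmetric compact convex set in $\R^n$ and let $\varphi:\R^n\to K$ be $1$-Lipschitz for the Euclidean norm. Then
\begin{equation}\label{eq:variance}
\Var(\varphi(G))\ls C\sum_{k=1}^n\min\left\{1,\frac{r_k(K)}{\sqrt{k}}\right\}^{3/2}.
\end{equation}
\end{theorem}

For the proof we find a location and a scale at which the linear part of $\varphi$ accounts for a fixed proportion of the local variance. Dvoretzky's theorem then turns the singular values of this linear part into Euclidean balls inside projections of $K$. The choice of scale is in the spirit of quantitative differentiation, as in \cite{HN}, but we ask for much less than a good affine approximation, and so we lose nothing in the dimension.

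In Section 4 we apply \eqref{eq:variance} to the nearest point maps onto the dilates of $K$ and integrate over the dilation parameter. The representation of the Gaussian width through these maps appears in the work of Pathak and Zhivotovskiy \cite{PZ}. Section 7 discusses optimality.

\section{Notation and background material}

The Euclidean norm is $\|\cdot\|_2$ and its unit ball is $B_2^n$. We write $G_{n,k}$ for the set of $k$-dimensional subspaces of $\R^n$, and $B_F$, $S_F$ for the unit ball and unit sphere of a subspace $F$. Volume in the appropriate dimension is $|\cdot|$; recall that $\omega_k^{1/k}\simeq k^{-1/2}$. The operator $a\otimes b$ sends $x$ to $\langle x,b\rangle a$, and $\|\cdot\|_{\rm op}$, $\|\cdot\|_{\HS}$ are the operator and Hilbert--Schmidt norms. Symmetric always means symmetric about the origin. Constants $c,C,c_1,\ldots$ are positive and absolute unless a parameter is shown, and $a\simeq b$ means $ca\ls b\ls Ca$. General references are \cite{AGA} and \cite{BGVV}.

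\subsection{Projections}

Let $K$ be a symmetric compact convex set. Since $h_{P_F(K)}=h_K$ on $F$, we have
\begin{equation}\label{eq:rk}
r_k(K)=\max_{F\in G_{n,k}}\ \min_{\theta\in S_F}h_K(\theta).
\end{equation}
Thus $r_k(K)$ is non-increasing in $k$, and it is monotone and homogeneous in $K$. For every subspace $E$, the number $r_k(P_E(K))$ computed in $E$ is at most $r_k(K)$. We set
$$\rho_k(K)=r_k(K)/\sqrt{k}.$$
For an arbitrary compact convex set $K$, the Rogers--Shephard inequality $|A-A|\ls 4^k|A|$ for convex $A\subset\R^k$, applied to $A=P_F(K)$, gives
\begin{equation}\label{eq:RS}
r_k(K-K)\ls v_k(K-K)\ls 4v_k(K).
\end{equation}

We use Dvoretzky's theorem in the form due to V.~Milman (see \cite[Chapter 5]{AGA}), for the seminorm $h_T$.

\begin{fact}\label{fact:dvoretzky}
There is an absolute constant $c_0\in(0,1)$ with the following property. If $T\subseteq RB_2^m$ is a symmetric compact convex set, then
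$$r_k(T)\gr\frac{\ell^*(T)}{2\sqrt{m}}\qquad\hbox{for all}\quad 1\ls k\ls\max\bigl\{1,\ c_0(\ell^*(T)/R)^2\bigr\}.$$
\end{fact}

The case $k=1$ only says that the maximum of $h_T$ on the sphere is at least its average.

\subsection{Hermite expansions}

Let $\varphi:\R^n\to\R^n$ be Lipschitz, with derivative $D\varphi$. Write $\varphi=\sum_{d\gr0}\varphi_d$ for its orthogonal expansion into Hermite components of degree $d$, and set $a_d=\E\|\varphi_d(G)\|_2^2$. The entries of $D\varphi_d$ are Hermite components of degree $d-1$, and
\begin{equation}\label{eq:energy}
\E\|D\varphi_d(G)\|_{\HS}^2=da_d,\qquad\sum_{d\gr1}da_d=\E\|D\varphi(G)\|_{\HS}^2<\infty.
\end{equation}
Let $G'$ be an independent copy of $G$. Mehler's formula states that, for square integrable $f=\sum_df_d$ and $0\ls\varepsilon\ls1$,
\begin{equation}\label{eq:mehler}
\E\bigl[f(\sqrt{1-\varepsilon}\,G'+\sqrt{\varepsilon}\,G)\,\big|\,G'\bigr]=\sum_{d\gr0}(1-\varepsilon)^{d/2}f_d(G').
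\end{equation}

\subsection{Log-concave measures and centroid bodies}

A random vector $X$ is log-concave if it has a density $e^{-V}$ with $V:\R^n\to(-\infty,\infty]$ convex. It is isotropic if it is centered and has identity covariance. We denote by $\vartheta(X)$ the least $\vartheta$ such that $\Var(f(X))\ls\vartheta^2\,\E\|\nabla f(X)\|_2^2$ for all locally Lipschitz real functions $f$. This number is finite for log-concave $X$, and $\vartheta(G)=1$. If $X,Y$ are independent and log-concave, then $X+Y$ is log-concave and $\vartheta(X+Y)^2\ls\vartheta(X)^2+\vartheta(Y)^2$.

\begin{fact}[Caffarelli, \cite{Caf}]\label{fact:caffarelli}
A probability measure on $\R^n$ with density $e^{-W(x)-\|x\|_2^2/2}$, where $W:\R^n\to(-\infty,\infty]$ is convex, is the law of $T(G)$ for a $1$-Lipschitz map $T:\R^n\to\R^n$. In particular, its covariance matrix is at most the identity.
\end{fact}

\begin{fact}[see \cite{BKL}, \cite{BK}]\label{fact:KLS}
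If $X$ is isotropic and log-concave in $\R^n$, then $\vartheta(X)\ls C$.
\end{fact}

The remaining facts are needed only in Section 6. Let $\mu$ be an isotropic log-concave measure on $\R^n$. For $q\gr1$, the centroid body $Z_q(\mu)$ has support function $y\mapsto\|\langle\cdot,y\rangle\|_{L_q(\mu)}$. The marginal $\pi_F\mu$ on a subspace $F$ is isotropic and log-concave, and $P_F(Z_q(\mu))=Z_q(\pi_F\mu)$. By Borell's lemma,
\begin{equation}\label{eq:borell}
Z_p(\mu)\subseteq Z_q(\mu)\subseteq c_1\frac{q}{p}Z_p(\mu),\qquad 1\ls p\ls q.
\end{equation}
The slicing theorem of Klartag and Lehec \cite{KL} states that the density of $\mu$ is bounded by $C^n$. Finally,
\begin{equation}\label{eq:volZq}
|Z_q(\mu)|^{1/n}\simeq\sqrt{q/n},\qquad 1\ls q\ls n.
\end{equation}
The upper bound is due to Paouris \cite{Paouris}. The lower bound follows from \cite{LYZ} and the slicing theorem.

\section{Lipschitz images of the Gaussian measure}

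This section contains the proof of Theorem~\ref{th:variance}. We first show that a random vector which is well correlated with a Gaussian vector forces a large ball into a projection of any symmetric convex set containing its values.

\begin{lemma}\label{lem:ball}
Let $T$ be a symmetric compact convex set in $\R^m$. Let $\xi$ be a standard Gaussian vector in $\R^m$ and let $Y$ be a random vector with values in $T$, on the same probability space. Assume that
$$\E\langle Y,\xi\rangle\gr m\lambda\qquad\hbox{and}\qquad\E\|Y\|_2^2\ls Am\lambda^2$$
for some $\lambda>0$ and $A\gr1$. Then there is an integer $k$ with $c(A)m\ls k\ls m$ and $r_k(T)\gr\lambda\sqrt{m}/4$, where $c(A)=c_0/(384A^3)$.
\end{lemma}

\noindent{\it Proof.} Set $\alpha^2=48A^3$ and $R=\alpha\lambda\sqrt{m}$. Markov's inequality gives ${\mathbb P}(\|Y\|_2>R)\ls A/\alpha^2$. Since $\E\|\xi\|_2^4\ls3m^2$, H\"older's inequality yields
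$$\E\bigl[\|Y\|_2\|\xi\|_2{\bf 1}_{\{\|Y\|_2>R\}}\bigr]\ls(Am\lambda^2)^{1/2}(3m^2)^{1/4}(A/\alpha^2)^{1/4}=\frac{m\lambda}{2}.$$
Let $T'=T\cap RB_2^m$. The vector $Y{\bf 1}_{\{\|Y\|_2\ls R\}}$ takes values in $T'$, and hence
$$\ell^*(T')\gr\E\bigl[\langle Y,\xi\rangle{\bf 1}_{\{\|Y\|_2\ls R\}}\bigr]\gr\frac{m\lambda}{2}.$$
In particular $(\ell^*(T')/R)^2\gr m/(192A^3)$. We apply Fact~\ref{fact:dvoretzky} to $T'$ with $k=\max\{1,\lfloor c_0m/(192A^3)\rfloor\}$, and use $\max\{1,\lfloor x\rfloor\}\gr x/2$. \hfill$\Box$

\medskip

The linear part of a bounded measurable map $\psi:\R^n\to\R^n$ is the operator $\E[\psi(G)\otimes G]$. When it carries a fixed proportion of the variance, Lemma~\ref{lem:ball} can be applied to most of its singular values.

\begin{proposition}\label{prop:linear}
Let $K$ be a symmetric compact convex set in $\R^n$, and let $\psi:\R^n\to K$ be measurable, with linear part $L$. If
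$$\Var(\psi(G))\ls8\|L\|_{\HS}^2\qquad\hbox{and}\qquad\|L\|_{\rm op}\ls\delta$$
for some $\delta>0$, then
$$\|L\|_{\HS}^2\ls C\sum_{k=1}^n\min\{\delta,\rho_k(K)\}^2.$$
\end{proposition}

\noindent{\it Proof.} Write $L=\sum_i\lambda_i\,u_i\otimes f_i$, where $0<\lambda_i\ls\delta$ and $(u_i)$, $(f_i)$ are orthonormal systems. For $j\gr1$ set
$$t_j=2^{-j}\delta,\qquad I_j=\{i:t_j<\lambda_i\ls2t_j\},\qquad s_j=\sum_{i\in I_j}\lambda_i^2.$$
We consider only those $j$ for which $I_j$ is non-empty, and denote its cardinality by $m_j$. Then $s_j\ls4m_jt_j^2$ and $\sum_js_j=\|L\|_{\HS}^2$. Let $E_j={\rm span}\{u_i:i\in I_j\}$ and define
$$Y_j=P_{E_j}\bigl(\psi(G)-\E\psi(G)\bigr),\qquad\xi_j=\sum_{i\in I_j}\langle G,f_i\rangle u_i.$$
The vector $\xi_j$ is standard Gaussian in $E_j$, the vector $Y_j$ takes values in $2P_{E_j}(K)$, and
\begin{equation}\label{eq:corr}
\E\langle Y_j,\xi_j\rangle=\sum_{i\in I_j}\langle Lf_i,u_i\rangle=\sum_{i\in I_j}\lambda_i\gr m_jt_j.
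\end{equation}

Let $J$ be the set of those $j$ for which $\E\|Y_j\|_2^2\ls16s_j$. The subspaces $E_j$ are mutually orthogonal, so
$$\sum_{j\notin J}s_j\ls\frac{1}{16}\sum_j\E\|Y_j\|_2^2\ls\frac{1}{16}\Var(\psi(G))\ls\frac12\|L\|_{\HS}^2.$$
It follows that
\begin{equation}\label{eq:good}
\|L\|_{\HS}^2\ls2\sum_{j\in J}s_j\ls8\sum_{j\in J}m_jt_j^2.
\end{equation}

Fix $j\in J$. We have $\E\|Y_j\|_2^2\ls64m_jt_j^2$. By \eqref{eq:corr}, Lemma~\ref{lem:ball} applies to $T=2P_{E_j}(K)$ with $A=64$ and $\lambda=t_j$. It provides an integer $k$ with $c_2m_j\ls k\ls m_j$ and $r_k(K)\gr t_j\sqrt{m_j}/8$, where $c_2=c(64)$. In particular, $\rho_k(K)\gr t_j/8$. The sequence $\rho_k(K)$ is non-increasing, so the counting function $\nu(t)={\rm card}\{k:\rho_k(K)\gr t\}$ satisfies
$$\nu(t)\gr c_2m_j\qquad\hbox{for all }0<t\ls t_j/8.$$
The intervals $(t_j/16,t_j/8]$ are disjoint and lie in $(0,\delta)$. Therefore
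$$\sum_{k=1}^n\min\{\delta,\rho_k(K)\}^2=\int_0^\delta2t\,\nu(t)\,dt\gr\sum_{j\in J}c_2m_j\int_{t_j/16}^{t_j/8}2t\,dt=\frac{3c_2}{256}\sum_{j\in J}m_jt_j^2.$$
Together with \eqref{eq:good}, this proves the proposition. \hfill$\Box$

\medskip

A Lipschitz map need not satisfy the first hypothesis of Proposition~\ref{prop:linear}; its linear part may even vanish. The next lemma shows that the hypothesis holds after a translation and a rescaling, and that little variance is lost in this step.

\begin{lemma}\label{lem:scale}
Let $\varphi:\R^n\to\R^n$ be bounded and $1$-Lipschitz. There exist $z\in\R^n$ and $\delta\in(0,1]$ such that the map $\psi(x)=\varphi(z+\delta x)$ and its linear part $L$ satisfy $\|L\|_{\rm op}\ls\delta$ and
\begin{equation}\label{eq:scale}
\Var(\psi(G))+\sqrt{\delta}\,\Var(\varphi(G))\ls8\|L\|_{\HS}^2.
\end{equation}
\end{lemma}

\noindent{\it Proof.} We may assume that $\varphi$ is not constant. For $\varepsilon\in(0,1]$ and $y\in\R^n$, let
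$$\psi_{\varepsilon,y}(x)=\varphi(\sqrt{1-\varepsilon}\,y+\sqrt{\varepsilon}\,x).$$
Denote the variance of $\psi_{\varepsilon,y}(G)$ by $\sigma^2(\varepsilon,y)$ and the linear part of $\psi_{\varepsilon,y}$ by $L(\varepsilon,y)$. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
L(\varepsilon,y)=\sqrt{\varepsilon}\ \E\,D\varphi(\sqrt{1-\varepsilon}\,y+\sqrt{\varepsilon}\,G).
\end{equation}
In particular $\|L(\varepsilon,y)\|_{\rm op}\ls\sqrt{\varepsilon}$.

We now average over $y=G'$, using the notation of Section 2.2. Mehler's formula for $\varphi$ gives
$$V(\varepsilon):=\E\,\sigma^2(\varepsilon,G')=\sum_{d\gr1}a_d\bigl(1-(1-\varepsilon)^d\bigr).$$
By \eqref{eq:energy}, the function $V$ is continuously differentiable on $[0,1]$. Also $V(0)=0$ and $V(1)=\Var(\varphi(G))>0$. Mehler's formula for $D\varphi$, combined with \eqref{eq:energy} and \eqref{eq:ibp}, gives
\begin{equation}\label{eq:derivative}
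\E\|L(\varepsilon,G')\|_{\HS}^2=\varepsilon\sum_{d\gr1}da_d(1-\varepsilon)^{d-1}=\varepsilon V'(\varepsilon).
\end{equation}

The function $\varepsilon^{-1/4}V(\varepsilon)$ is continuous on $(0,1]$ and tends to $0$ as $\varepsilon\to0$. It therefore attains its maximum at some $\varepsilon\in(0,1]$. At this point its left derivative is non-negative and its value is at least $V(1)$. In other words,
$$4\varepsilon V'(\varepsilon)\gr V(\varepsilon)\gr\varepsilon^{1/4}V(1).$$
By \eqref{eq:derivative} we get
$$8\,\E\|L(\varepsilon,G')\|_{\HS}^2\gr\E\,\sigma^2(\varepsilon,G')+\varepsilon^{1/4}\Var(\varphi(G)).$$
Hence there is a point $y$ for which $8\|L(\varepsilon,y)\|_{\HS}^2\gr\sigma^2(\varepsilon,y)+\varepsilon^{1/4}\Var(\varphi(G))$. We take $z=\sqrt{1-\varepsilon}\,y$ and $\delta=\sqrt{\varepsilon}$. \hfill$\Box$

\medskip

\noindent{\it Proof of Theorem~\ref{th:variance}.} Let $\psi$, $L$ and $\delta$ be given by Lemma~\ref{lem:scale}. The map $\psi$ takes values in $K$ and satisfies both hypotheses of Proposition~\ref{prop:linear}. Using \eqref{eq:scale} again, and then $\delta\ls1$, we obtain
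$$\Var(\varphi(G))\ls\frac{8}{\sqrt{\delta}}\|L\|_{\HS}^2\ls\frac{C}{\sqrt{\delta}}\sum_{k=1}^n\min\{\delta,\rho_k(K)\}^2\ls C\sum_{k=1}^n\min\{1,\rho_k(K)\}^{3/2}.$$
This is \eqref{eq:variance}. \hfill$\Box$

\begin{remark}\rm
Maximizing $\varepsilon^{p/2-1}V(\varepsilon)$ instead, one can replace the exponent $3/2$ by any $p\in(1,2)$, with a constant depending on $p$. In the next section we only need an exponent larger than $1$.
\end{remark}

\section{Estimates for the mean width}

For a compact convex set $K$, let $\Pi_K(y)$ be the point of $K$ nearest to $y$. The map $\Pi_K$ is $1$-Lipschitz, and it is odd if $K$ is symmetric. We include a proof of the following identity (compare \cite{PZ}).

\begin{lemma}\label{lem:identity}
If $K$ is a compact convex set containing the origin, then for every $y\in\R^n$,
\begin{equation}\label{eq:identity}
h_K(y)=\frac12\int_0^\infty\|\Pi_{tK}(y)\|_2^2\,\frac{dt}{t^2}.
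\end{equation}
\end{lemma}

\noindent{\it Proof.} The function
$$m(t)=\max_{x\in K}\Bigl(\langle x,y\rangle-\frac t2\|x\|_2^2\Bigr)$$
is convex and Lipschitz on $[0,\infty)$. We have $m(0)=h_K(y)$ and $0\ls m(t)\ls\|y\|_2^2/(2t)$ for $t>0$. Completing the square shows that the maximum is attained at $x_t=\Pi_K(y/t)=t^{-1}\Pi_{tK}(y)$. Thus $-\|x_t\|_2^2/2$ is a subgradient of $m$ at $t$, and it equals $m'(t)$ for almost every $t$. Integration over $(0,\infty)$ gives \eqref{eq:identity}. \hfill$\Box$

\medskip

\noindent{\it Proof of Theorem~\ref{th:gauss}.} Suppose first that $K$ is symmetric. Then $\Pi_{tK}(G)$ has mean zero, and Theorem~\ref{th:variance} gives
$$\E\|\Pi_{tK}(G)\|_2^2\ls C\sum_{k=1}^n\min\{1,t\rho_k(K)\}^{3/2}.$$
For every $\rho\gr0$ we have
$$\int_0^\infty\min\{1,t\rho\}^{3/2}\,\frac{dt}{t^2}=\rho\left(\int_0^1\frac{ds}{\sqrt{s}}+\int_1^\infty\frac{ds}{s^2}\right)=3\rho.$$
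Hence Lemma~\ref{lem:identity} and Fubini's theorem yield
\begin{equation}\label{eq:symmetric}
\ell^*(K)\ls\frac{3C}{2}\sum_{k=1}^n\frac{r_k(K)}{\sqrt{k}}.
\end{equation}
For a general $K$ we have $\ell^*(K)=\frac12\ell^*(K-K)$. We apply \eqref{eq:symmetric} to $K-K$ and use \eqref{eq:RS}. \hfill$\Box$

\medskip

To treat a log-concave vector we condition on a noisy observation of it. The comparison of variances in the next proof is a known tool from stochastic localization; see Klartag \cite{Klartag}.

\begin{proposition}\label{prop:lc-variance}
Let $X$ be a log-concave random vector in $\R^n$ with $\vartheta(X)\ls1$. If $K$ is a symmetric compact convex set and $\varphi:\R^n\to K$ is $1$-Lipschitz, then
$$\Var(\varphi(X))\ls C\sum_{k=1}^n\min\{1,\rho_k(K)\}^{3/2}.$$
\end{proposition}

\noindent{\it Proof.} Let $Z=X+G$, with $G$ independent of $X$. Then $\vartheta(Z)^2\ls2$. If $e^{-V}$ is the density of $X$, the conditional law $\mu_z$ of $X$ given $Z=z$ has density proportional to
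$$\exp\bigl(-V(x)+\langle x,z\rangle-\|x\|_2^2/2\bigr).$$
By Fact~\ref{fact:caffarelli}, it is the law of $T_z(G)$ for a $1$-Lipschitz map $T_z$, and its covariance matrix is at most the identity.

Let $f$ be a coordinate of $\varphi$ and set $u(z)=\int f\,d\mu_z$. For a unit vector $\theta$, differentiation under the integral sign gives
$$\langle\nabla u(z),\theta\rangle={\rm Cov}_{\mu_z}\bigl(f,\langle\cdot,\theta\rangle\bigr).$$
The Cauchy--Schwarz inequality shows that $\|\nabla u(z)\|_2^2\ls\Var_{\mu_z}(f)$. By the Poincar\'e inequality for $Z$,
$$\Var(f(X))=\E\,\Var_{\mu_Z}(f)+\Var(u(Z))\ls3\,\E\,\Var_{\mu_Z}(f).$$
Summing over the coordinates we get $\Var(\varphi(X))\ls3\sup_z\Var\bigl(\varphi(T_z(G))\bigr)$. Each $\varphi\circ T_z$ is a $1$-Lipschitz map into $K$, so Theorem~\ref{th:variance} applies. \hfill$\Box$

\medskip

\noindent{\it Proof of Theorem~\ref{th:logconcave}.} Let $X'$ be an independent copy of $X$, and set $W=(X-X')/(\sqrt2\,\vartheta(X))$. This vector is symmetric and log-concave, and $\vartheta(W)\ls1$. Since $X'$ is centered, Jensen's inequality gives
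$$\E\,h_K(X)\ls\E\,h_K(X-X')=\frac{\vartheta(X)}{\sqrt2}\,\E\,h_{K-K}(W).$$
The vectors $\Pi_{t(K-K)}(W)$ have mean zero. We may therefore repeat the proof of \eqref{eq:symmetric}, with Proposition~\ref{prop:lc-variance} in place of Theorem~\ref{th:variance}, to get $\E\,h_{K-K}(W)\ls C\sum_k\rho_k(K-K)$. The second inequality in \eqref{eq:lc} is \eqref{eq:RS}, and the isotropic case follows from Fact~\ref{fact:KLS}. \hfill$\Box$

\section{Entropy estimates and sample continuity}

\noindent{\it Proof of Theorem~\ref{th:dudley}.} Write $N(\varepsilon)=N(K,\varepsilon B_2^n)$. Projecting a covering of $K$ onto $F\in G_{n,k}$, we see that $|P_F(K)|\ls N(\varepsilon)\varepsilon^k\omega_k$. Thus $v_k(K)>e\varepsilon$ implies $k<\log N(\varepsilon)$. Since $\sum_{k\ls x}k^{-1/2}\ls2\sqrt{x}$, we obtain
$$\sum_{k=1}^n\frac{v_k(K)}{\sqrt{k}}=e\int_0^\infty\sum_{k:\,v_k(K)>e\varepsilon}\frac{1}{\sqrt{k}}\ d\varepsilon\ls2e\int_0^\infty\sqrt{\log N(\varepsilon)}\,d\varepsilon.$$
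The result follows from Theorem~\ref{th:logconcave}. \hfill$\Box$

\begin{remark}\rm
Convexity cannot be omitted. For the set $\{\pm e_1,\ldots,\pm e_n\}$ the entropy integral is of order $\sqrt{\log(1+n)}$. If $X$ has independent symmetric exponential coordinates, the expected maximum over this set is of order $\log(1+n)$.
\end{remark}

\noindent{\it Proof of Theorem~\ref{th:GC}.} Let $(g_x)$ be the isonormal process, let $D$ be a countable dense subset of $K$, and define
$$\Omega(\varepsilon)=\sup\{|g_x-g_y|:x,y\in D,\ \|x-y\|\ls\varepsilon\}.$$
Let $T$ be the absolute convex hull of finitely many differences $x-y$ of this form. It is a finite-dimensional subset of $K-K$ and lies in the ball of radius $\varepsilon$. By the Rogers--Shephard inequality, $v_k(T)\ls\min\{\varepsilon,4v_k(K)\}$. Theorem~\ref{th:gauss} in the span of $T$, followed by monotone convergence, gives
$$\E\,\Omega(\varepsilon)\ls C\sum_{k=1}^\infty\frac{\min\{\varepsilon,4v_k(K)\}}{\sqrt{k}}.$$
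By dominated convergence, the right-hand side tends to $0$ with $\varepsilon$. Since $\Omega$ is monotone, $\Omega(\varepsilon)\to0$ almost surely. The process is thus almost surely uniformly continuous on $D$, and its continuous extension to $K$ is the required version. \hfill$\Box$

\section{Centroid bodies and random polytopes}

We use the comparison between $K_N$ and $Z_{\log N}(\mu)$ from \cite{DGT} and \cite{GHT} in the following standard one-dimensional form.

\begin{lemma}\label{lem:compare}
If $N\gr3$ and $q=\log N$, then $\E\,h_{K_N}(y)\simeq h_{Z_q(\mu)}(y)$ for every $y\in\R^n$.
\end{lemma}

\noindent{\it Proof.} Let $y\neq0$ and $\eta_i=|\langle x_i,y\rangle|$, so that $h_{K_N}(y)=\max_i\eta_i$. The upper bound follows from $\E\max_i\eta_i\ls(N\,\E\eta_1^q)^{1/q}=e\|\eta_1\|_q$.

By \eqref{eq:borell}, there is an absolute constant $\beta\gr e$ such that $\|\eta_1\|_{2p}\ls\beta\|\eta_1\|_p$ for all $p\gr1$. Take $p=\max\{1,q/(2\log\beta)\}$. The Paley--Zygmund inequality gives
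$${\mathbb P}\bigl(\eta_1\gr\tfrac12\|\eta_1\|_p\bigr)\gr\frac{1}{4\beta^{2p}}\gr\frac{1}{4\beta^2N}.$$
By independence, $\max_i\eta_i\gr\frac12\|\eta_1\|_p$ with probability at least an absolute constant. Since $p\ls q\ls2p\log\beta$, \eqref{eq:borell} also gives $\|\eta_1\|_p\gr c\|\eta_1\|_q$. \hfill$\Box$

\medskip

\noindent{\it Proof of Theorem~\ref{th:polytope}.} Conditioning on $Y$ and using Lemma~\ref{lem:compare}, we get the equivalence in the middle of \eqref{eq:polytope}.

For the upper bound, we estimate the volume numbers of $Z_q(\mu)$ as in \cite{EM}. Let $F\in G_{n,k}$. If $k\gr q$, then \eqref{eq:volZq} applied to $\pi_F\mu$ gives $|P_F(Z_q(\mu))|^{1/k}\ls C\sqrt{q/k}$. If $k<q$, then \eqref{eq:borell} gives
$$|P_F(Z_q(\mu))|^{1/k}\ls c_1\frac qk\,|Z_k(\pi_F\mu)|^{1/k}\ls C\frac qk.$$
Theorem~\ref{th:logconcave} now shows that
$$\E\,h_{Z_q(\mu)}(Y)\ls C\sum_{k<q}\frac qk+C\sum_{q\ls k\ls n}\sqrt{q/k}\ls C'\bigl(q\log(1+q)+\sqrt{qn}\bigr).$$

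For the lower bound, \eqref{eq:volZq} and the Blaschke--Santal\'o inequality give $|Z_q(\mu)^\circ|^{1/n}\ls C/\sqrt{qn}$, where $Z_q(\mu)^\circ$ is the polar body. The density of $Y$ is at most $C^n$, so
$${\mathbb P}\bigl(h_{Z_q(\mu)}(Y)\ls t\bigr)\ls C^n|tZ_q(\mu)^\circ|\ls\bigl(C't/\sqrt{qn}\bigr)^n.$$
This is at most $1/2$ for $t=\sqrt{qn}/(2C')$, and the lower bound follows.

Finally, suppose that $x_1$ and $Y$ have independent symmetric exponential coordinates of variance $1$. Jensen's inequality gives $h_{Z_q(\mu)}(y)\gr cq\|y\|_\infty$, and $\E\|Y\|_\infty\gr c\log(1+n)$. Since $q\ls n$, we get $\E\,h_{Z_q(\mu)}(Y)\gr c'q\log(1+q)$. Combined with the general lower bound, this shows that the upper bound is attained. \hfill$\Box$

\section{Remarks on optimality}

The bound of Theorems~\ref{th:gauss} and~\ref{th:logconcave} can be reversed for boxes, whatever the isotropic log-concave vector.

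\begin{proposition}\label{prop:box}
Let $Q=\prod_{i=1}^n[-a_i,a_i]$, where $a_i>0$. For every isotropic log-concave random vector $X$,
$$\sum_{k=1}^n\frac{v_k(Q)}{\sqrt{k}}\ls C\sum_{i=1}^na_i\simeq\E\,h_Q(X).$$
\end{proposition}

\noindent{\it Proof.} We have $\E\,h_Q(X)=\sum_ia_i\,\E|X_i|$, and $\E|X_i|\simeq1$ by \eqref{eq:borell}. Let $F\in G_{n,k}$. For an index set $I$ of cardinality $k$, let $d_I$ be the absolute value of the determinant of $(P_Fe_i)_{i\in I}$ in $F$. The Cauchy--Binet formula gives $\sum_Id_I^2=1$. By the formula for the volume of a zonotope and the Cauchy--Schwarz inequality, for every $\tau>0$,
$$|P_F(Q)|=2^k\sum_Id_I\prod_{i\in I}a_i\ls2^k\Bigl(\sum_I\prod_{i\in I}a_i^2\Bigr)^{1/2}\ls(2\tau)^ke^{\Phi(\tau)/2},$$
where $\Phi(\tau)=\sum_i\log(1+a_i^2/\tau^2)$. The function $\Phi$ decreases from $\infty$ to $0$. Defining $\tau_k$ by $\Phi(\tau_k)=k$, we obtain
\begin{equation}\label{eq:tau}
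v_k(Q)/\sqrt{k}\ls C\tau_k.
\end{equation}
The number of $k$ with $\tau_k>\tau$ is at most $\Phi(\tau)$. Hence $\sum_k\tau_k\ls\int_0^\infty\Phi(\tau)\,d\tau=\pi\sum_ia_i$. \hfill$\Box$

\begin{remark}\label{rem:critical}\rm
Let $Q=\{x\in\ell_2:|x_i|\ls a_i\hbox{ for all }i\}$, where $a_i=1/(i\log(1+i))$. This set is compact and convex. The isonormal process is almost surely unbounded on it, because $\sum_ia_i=\infty$. Estimate \eqref{eq:tau} remains valid, by approximation with finite-dimensional boxes. We have $a_i/a_k\ls(k/i)^2$ for $i\ls k$ and $a_i/a_k\ls k/i$ for $i>k$. Therefore
$$\Phi(Ma_k)\ls k\int_0^1\log(1+M^{-2}s^{-4})\,ds+kM^{-2}\ls k$$
if $M$ is a large enough absolute constant. Thus $\tau_k\ls Ma_k$, and $v_k(Q)\ls C/(\sqrt{k}\log(1+k))$. The threshold $\gamma>1$ mentioned after Theorem~\ref{th:GC} is therefore exact.
\end{remark}

\begin{remark}\label{rem:termwise}\rm
We explain why Theorem~\ref{th:gauss} cannot be obtained by improving the reverse Urysohn inequality. The operator $M=\E[\nabla h_K(G)\otimes G]$ is positive semidefinite and has trace $\ell^*(K)$. Let $\lambda_1\gr\cdots\gr\lambda_n$ be its eigenvalues, and let $F$ be spanned by the first $k$ eigenvectors. If $S$ is a positive definite operator on $F$ with determinant $1$, then
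$$\ell^*(SP_F(K))\gr\E\langle\nabla h_K(G),SP_FG\rangle={\rm tr}(SP_FM|_F)\gr k\lambda_k.$$
By \cite{PP}, the infimum of the left-hand side over $S$ is at most $C\sqrt{k\log(1+k)}\,v_k(K)$. This gives
$$\lambda_k\ls C\sqrt{\log(1+k)}\ \frac{v_k(K)}{\sqrt{k}},$$
and summation yields \eqref{eq:MP} with the square root of the logarithm. For the cross-polytope $K=B_1^n$ we have $\lambda_n\simeq\sqrt{\log(1+n)}/n$ and $v_n(K)/\sqrt{n}\simeq1/n$. So the logarithm cannot be removed from the individual terms; it disappears only from their sum.
\end{remark}

\footnotesize
\medskip

\noindent\textbf{MSC:} Primary 52A23; Secondary 46B06, 60G15, 60D05.

\end{document}
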